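# Optimal regularity for Tresca friction in three-dimensional elasticity and Stokes flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that solutions of the three-dimensional Lamé and Stokes systems with Tresca friction on a smooth boundary are $C^{1,1/2}$. This is optimal, and it holds for every Poisson ratio. The stick–slip interface is $C^{1,\alpha}$ near its nondegenerate points. Following an idea of Allen and Shi, we first separate the phases and then transfer regularity from a one-phase obstacle problem. Here every slip direction is a phase, and there is no maximum principle.

## 1. The problem and the result

Let $\Omega\subset\mathbb R^3$ lie on one side of a relatively open $C^\infty$ piece $\Sigma$ of its boundary, with outer normal $\mathbf n$. For $-1<\nu\le\frac12$, consider weak solutions $(\mathbf u,\Pi)\in H^1\times L^2$ of

$$-\operatorname{div}S=\mathbf b,\qquad S=\nabla\mathbf u+\nabla\mathbf u^T-\Pi I,\qquad(1-2\nu)\Pi+2\nu\operatorname{div}\mathbf u=0.\tag{1.1}$$

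This is isotropic elasticity with Poisson ratio $\nu$ when $\nu<\frac12$, and the Stokes system when $\nu=\frac12$. On $\Sigma$ we impose Tresca's law

$$(S\mathbf n)_{\tan}=-g\sigma,\qquad|\sigma|\le1,\qquad\sigma\cdot\mathbf u_{\tan}=|\mathbf u_{\tan}|,\tag{1.2}$$

together with one of two normal conditions:

- **(B)** $\mathbf u\cdot\mathbf n=0$;
- **(N)** $\mathbf n\cdot S\mathbf n$ is a given Lipschitz function.

These are the Euler–Lagrange conditions for energies containing $\int_\Sigma g|\mathbf u_{\tan}|$. They include the friction problem of Duvaut and Lions [DL, Ch. III] and Fujita's threshold-slip problem [Fu]. The *free boundary* $\mathcal F$ is the boundary in $\Sigma$ of the slip set $\{\mathbf u_{\tan}\ne0\}$.

**Theorem 1.** Let $\mathbf b\in L^\infty$ and $0<g\in C^\gamma(\Sigma)$, where $\frac12<\gamma<1$. There is $\delta>0$ such that every solution has the following properties.

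1. $\mathbf u\in C^{1,1/2}_{\rm loc}(\Omega\cup\Sigma)$, $\Pi\in C^{1/2}_{\rm loc}(\Omega\cup\Sigma)$ and $\sigma\in C^{1/2}_{\rm loc}(\Sigma)$.
2. For each $x_0\in\mathcal F$ there are $c_{x_0}\ge0$ and a unit tangent vector $\omega_{x_0}$ such that, on $\Sigma$ and locally uniformly in $x_0$,
$$\mathbf u_{\tan}(x)=c_{x_0}\big((x-x_0)\cdot\omega_{x_0}\big)_+^{3/2}\,\sigma(x_0)+O(|x-x_0|^{3/2+\delta}).$$
3. The set $\{c_{x_0}>0\}$ is open in $\mathcal F$, and near each of its points $\mathcal F$ is a $C^{1,\delta/2}$ curve.

The exponent is sharp. The field $\mathbf u=(0,\ x_3+\operatorname{Re}(x_1+ix_3)^{3/2},\ 0)$, with $\Pi=0$ and $g=1$, is a solution in $\{x_3>0\}$ near $0$.

**Previous results.** For (1.1)–(1.2) in three dimensions, the best results I know are of Sobolev type. Difference quotients give $H^2$ regularity: see Saito [Sa] for the Stokes problem, and [Ne, KS] for such estimates for systems and elastic contact. Linear theory gives $W^{1,s}$ for all $s<\infty$, since the tangential traction is bounded. Neither gives a bounded stress.

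The $C^{1,1/2}$ theory was known for two related problems in which the boundary unknown is scalar:

- the scalar analogue of (1.2), by Allen, Lindgren and Petrosyan [ALP] and, in the parabolic case, Allen and Shi [AS];
- frictionless contact on a flat boundary, by Andersson [An] and Rüland and Shi [RS], after Schumann's $C^{1,\alpha}$ theorem [Sc].

To my knowledge all parts of Theorem 1 are new, including the Lipschitz continuity of $\mathbf u$. We do not treat Coulomb friction or points where the body leaves its support.

**Method.** Allen and Shi show that opposite phases cannot meet, because a monotonicity formula forces blow-ups to be piecewise linear. They then quote the one-phase theory. We follow this plan, but need new arguments for both steps.

In §3 the monotonicity formula is replaced by a scale-invariant inequality. It combines a nonlinear test field with a Mellin computation, in the spirit of Maz'ya's weighted positivity method [MM]. In §§4–6 the problem is reduced, up to quadratic errors, to a scalar nonlocal obstacle problem, for which we use a theorem of Ros-Oton and Weidner [RW].

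## 2. Reduction to the boundary

For $|q|\le\frac13$, define mutually inverse operators on maps $\mathbb R^2\to\mathbb R^2$ by the symbols

$$\hat T(\xi)=\frac{I-qR_\xi}{|\xi|},\qquad\hat L(\xi)=\frac{|\xi|(I+qR_\xi)}{1-q^2},\qquad R_\xi=\frac{2\,\xi\otimes\xi}{|\xi|^2}-I.$$

The *model problem* in an open set $\mathcal O\subset\mathbb R^2$ is

$$u=-TF,\quad F\in L^1\cap L^\infty(\mathbb R^2);\qquad F=g\sigma-f,\quad|\sigma|\le1,\quad\sigma\cdot u=|u|\ \text{ in }\mathcal O.\tag{2.1}$$

Here $f,g\in C^\gamma(\overline{\mathcal O})$ and $\inf g>0$. Put $K=[f]_\gamma+[g]_\gamma$. The rescaling $u(x_0+rx)/r$, $F(x_0+rx)$ preserves (2.1) and replaces $K$ by $Kr^\gamma$. Dividing $u,F,f,g$ by $g(x_0)$ normalizes $g(x_0)=1$.

**Lemma 2.** It suffices to prove the statements of Theorem 1 for $u$ and $\sigma$ in (2.1).

*Proof.* As in [Sc, RS], we compute the boundary operator. In $\{x_3>0\}$ the homogeneous system is solved by

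$$\mathbf w=\mathbf h+x_3\nabla\psi,\qquad\Pi_{\mathbf w}=4\nu\,\partial_3\psi,$$

where $\mathbf h,\psi$ are harmonic and $(3-4\nu)\partial_3\psi=-\operatorname{div}\mathbf h$. On $\{x_3=0\}$,

$$S_{i3}=\partial_3h_i+\partial_i(h_3+\psi)\quad(i=1,2),\qquad S_{33}=2\partial_3\big(h_3+(1-2\nu)\psi\big).$$

The homogeneous conditions (B) and (N) give $h_3=0$ and $h_3=-(1-2\nu)\psi$, respectively. The map from tangential displacement to tangential traction therefore has symbol $|\xi|I+\kappa\,\xi\otimes\xi/|\xi|$, with $\kappa=1/(3-4\nu)$ for (B) and $\kappa=\nu/(1-\nu)$ for (N). This symbol equals $c_0\hat L$, where $c_0>0$ and

$$q=\frac1{7-8\nu}\ \text{ for (B)},\qquad q=\frac\nu{2-\nu}\ \text{ for (N)}.$$

In both cases $|q|\le\frac13$.

Near a point of $\Sigma$, choose isothermal coordinates $\Phi$ on a disc $B$, with $|\partial_i\Phi|=\lambda$. Put $X(x,x_3)=\Phi(x)-x_3\lambda(x)\mathbf n(x)$. On $\{x_3=0\}$ we have $DX=\lambda\mathsf O$, with $\mathsf O(x)$ orthogonal. Express tangential fields in this frame, and let $\mathbf w$ be the half-space solution with tangential traction $-\lambda g\sigma1_B$.

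By Mikhlin's theorem, $\nabla\mathbf w$, $\Pi_{\mathbf w}$, $x_3\nabla^2\mathbf w$ and $x_3\nabla\Pi_{\mathbf w}$ lie in $L^s$ up to the boundary, locally, for every $s<\infty$. Transplant $(\mathsf O\mathbf w,\lambda^{-1}\Pi_{\mathbf w})$ to $\Omega$ by $X$. Each resulting error term is of lower order or carries a factor $x_3$.

The difference between $(\mathbf u,\Pi)$ and this pair thus solves the linear problem with force in $L^s$, divergence datum in $W^{1,s}$ and traction data in $W^{1-1/s,s}$. By linear regularity theory [ADN], it lies locally in $W^{2,s}\times W^{1,s}$, hence in $C^{1,\gamma}\times C^\gamma$.

So near the point, $\mathbf u_{\tan}=-T(c_0^{-1}\lambda g\sigma1_B)+h$ with $h\in C_c^{1,\gamma}$. This is (2.1), with threshold $c_0^{-1}\lambda g$ and $f=Lh$. Conversely, if $\sigma\in C^{1/2}$ near the point, Schauder estimates give $\mathbf w\in C^{1,1/2}$ and $\Pi_{\mathbf w}\in C^{1/2}$ there. ∎

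### Notation and linear facts

Fix $p=5/2$ and write $\|h\|_R=(|B_R|^{-1}\int_{B_R}|h|^p)^{1/p}$. For $0<\beta\le\frac12$ put

$$E(x,r)=\inf_c\|F(x+\cdot)-c\|_r,\qquad D_\beta(x,r)=\sup_{R\ge1}R^{-\beta}E(x,Rr).$$

Fix cutoffs $\eta\in C_c^\infty(B_{3/2})$ and $\chi\in C_c^\infty(B_4)$ with values in $[0,1]$, such that $\eta=1$ on $B_{5/4}$ and $\chi=1$ on $B_3$.

Suppose $|v|\le N(1+|x|)^{3/2}$. We write $Lv\doteq h$, meaning equality modulo constants, if $\int v\cdot L\psi=\int h\cdot\psi$ for all $\psi\in C_c^\infty$ of mean zero. This makes sense because $L\psi=O(|x|^{-4})$. It implies $\hat L\hat v=\hat h$ away from $\xi=0$. In particular, $v$ is affine if and only if $h$ is constant.

We use three standard facts about singular integrals. The first two also hold for the scalar operators of §4.

**(L1)** The commutator $[L,\eta]$ is bounded on $L^2$. For noninteger $b>0$ it maps $C^b_c$ to $C^b\cap L^1$, and $L^{-1}$ maps $C^b\cap L^1$ to $C^{b+1}_{\rm loc}$.

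**(L2)** If $Lv\doteq h$ as above, then $L(\chi v)=h+H$ in $B_2$, with $\|H\|_{C^2(B_2)}\le C(N+\|h\|_{L^1(B_2)})$. Consequently
$$L(\eta v)=\eta h+J,\qquad J=\eta H+[L,\eta](\chi v).$$

**(L3)** If $u=-TF$ and $D_\beta(0,1)\le\varepsilon$, there is an affine $\ell$ such that $v=u-\ell$ satisfies
$$R^{-1}\sup_{B_R}|v|+\|\nabla v\|_R+\|F-F_{B_1}\|_R\le C\varepsilon R^\beta\qquad(R\ge1).\tag{2.2}$$
Here $F_{B_1}$ is the average over $B_1$. Indeed, the Calderón–Zygmund estimate bounds the $L^p$ mean oscillation of $\nabla u$ on $B_R$ by $C\sum_{k\ge1}2^{-k}E(0,2^kR)$, and $p>2$.

## 3. Separation of the phases

**Proposition 3.** If $u$ solves (2.1), $x_0\in\mathcal O$ and $u(x_0)=0$, then $u(x)=o(|x-x_0|)$.

*Proof.* Normalize so that $x_0=0$, $B_1\subset\mathcal O$ and $g(0)=1$. Identify $\mathbb R^2$ with $\mathbb C$, so that $a\cdot b=\operatorname{Re}(a\bar b)$, and write $x=e^{t+i\theta}$. Let $\oint$ denote the mean over $\theta$, and put $h_k(t)=\oint he^{-ik\theta}$.

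**Step 1: the test field.** Fix $N\ge1$. All constants below are independent of $N$. In Steps 1–4, $\sigma$ stands for $\sigma1_{\{-N<t<0\}}$. Put

$$U=\frac u{|x|},\qquad W=\frac{T\sigma(x)-T\sigma(0)}{|x|}.$$

The kernel of $T$ is smooth away from $0$ and homogeneous of degree $-1$. Expand it by Taylor's formula, and use $f,g\in C^\gamma$ and $u(0)=0$. This gives a real-linear map $M$, independent of $N$, such that

$$U=-W+Me^{i\theta}+O(e^{\gamma t}+e^{-N-t})\qquad(-N\le t\le0).\tag{3.1}$$

In the same way, for some $w_\pm\in\mathbb C$ depending on $N$,

$$W=O(e^{-t})\quad(t\ge0),\qquad W=w_+e^{i\theta}+w_-e^{-i\theta}+O(e^{t+N})\quad(t\le-N).\tag{3.2}$$

Define

$$m(t)=\int_{-\infty}^te^{t'-t}\sigma_0(t')\,dt',\qquad\rho(t)=-3q\int_t^\infty e^{t-t'}\,\overline{\sigma_3(t')}\,dt',$$

$$\phi=\sigma-m-\rho e^{-i\theta},\qquad I_\pm=\int_{\mathbb R}\phi_{\pm1}\,dt.$$

We have $|m|\le1$ and $|\rho|\le3|q|\le1$. So the field $(1-|\rho|)m+\rho e^{-i\theta}$ has modulus at most $1$. For $-N<t<0$ we have $U\cdot\sigma=|U|$, and therefore

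$$0\le\oint U\cdot\phi+|\rho|\,m\cdot U_0.$$

Integrate over $(-N,0)$ and insert (3.1). Outside this interval $\phi$ decays exponentially and (3.2) applies. We obtain

$$\int_{\mathbb R}\oint W\cdot\phi\,dt\le\|\rho\|_{L^2}\|W_0\|_{L^2}+C\Big(1+\sum_\pm(|I_\pm|+|w_\pm|)\Big).\tag{3.3}$$

We will show that the left side absorbs the right side.

**Step 2: Mellin symbols.** Write $\hat h(s)=\int e^{-st}h(t)\,dt$ and $z=1+s$. In complex notation,
$$T\sigma=(-\Delta)^{-1/2}(\sigma-q\mathcal B\bar\sigma),$$
where $\mathcal B$ has symbol $e^{2i\arg\xi}$. The Fourier transform of $|x|^\lambda e^{ik\theta}$ is $2\pi G_k(\lambda)|\xi|^{-\lambda-2}e^{ik\arg\xi}$, where

$$G_k(\lambda)=(-i)^k\,2^{\lambda+1}\,\frac{\Gamma((k+\lambda+2)/2)}{\Gamma((k-\lambda)/2)}.$$

It follows that

$$\widehat{W_k}=A_k\Big(\widehat{\sigma_k}+q\,\frac{k-1-z}{k-1+z}\,\widehat{\overline{\sigma_{2-k}}}\Big),\qquad A_k=A_{-k}=\frac{G_k(z-1)}{G_k(z)}.\tag{3.4}$$

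This holds first for $T\sigma/|x|$ in $-2<\operatorname{Re}s<-1$. Subtracting $T\sigma(0)$ continues it to $-1<\operatorname{Re}s<0$. By (3.2) it extends to $s=i\tau$ for $\tau\ne0$.

The functional equation of $\Gamma$ gives, for $k\ge0$ and $n\ge1$,

$$A_k=\frac{\zeta_k}{(k-1-s)(k+1+s)},\qquad\zeta_k=(k+s)\frac{\Gamma(\frac{k+s}2)\Gamma(\frac{k+1-s}2)}{\Gamma(\frac{k-s}2)\Gamma(\frac{k+1+s}2)},$$

$$A_0=\frac s{(1+s)\zeta_1},\qquad\frac{A_{n+1}}{A_{n-1}}=\frac{(n-1-z)(n+z)}{(n+1+z)(n-z)}.\tag{3.5}$$

As $s\to0$, we have $A_1\sim-1/(2s)$ and $s\widehat{W_{\pm1}}\to-w_\pm$. Hence

$$w_+=\tfrac12(I_+-q\overline{I_+}),\qquad w_-=\tfrac12I_-.\tag{3.6}$$

Now let $s=i\tau$. The moduli and real parts of the symbols are even in $\tau$, so we estimate them for $\tau>0$. Put $\langle j\rangle=(j^2+\tau^2)^{1/2}$ and $\alpha_j=\arctan(\tau/j)$. For $k\ge1$, the product formula for $\Gamma$ gives $\zeta_k=\langle k\rangle e^{-i\delta_k}$, where

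$$\delta_k=\alpha_k-2\alpha_{k+1}+2\alpha_{k+2}-\dots=\int_0^\infty e^{-ky}\,\frac{\tanh(y/2)}y\,\sin(\tau y)\,dy.$$

This is the sine transform of a positive decreasing function, so $\delta_k\ge0$. Since $\delta_k+\delta_{k+1}=\alpha_k-\alpha_{k+1}$, we get $0\le\delta_k\le\alpha_k-\alpha_{k+1}$. Therefore

$$\operatorname{Re}\zeta_1\ge1,\qquad\operatorname{Re}\frac1{A_1}=\frac{\tau\langle2\rangle}{\langle1\rangle}\sin(\alpha_2+\delta_1)\ge\frac{\tau^2}{\langle1\rangle}.\tag{3.7}$$

For $k\ge2$ we get $0\le\arg A_k\le\alpha_{k-1}-\alpha_{k+1}\le\arcsin(1/k)\le\pi/6$, and

$$|A_k|=\frac{\langle k\rangle}{\langle k-1\rangle\langle k+1\rangle}\le1,\qquad\operatorname{Re}A_k\ge\frac{\langle k\rangle(k^2-1+\tau^2)}{\langle k-1\rangle^2\langle k+1\rangle^2}.\tag{3.8}$$

**Step 3: the quadratic form.** Formula (3.4) couples only the modes $1+n$ and $1-n$. The transform of $1_{\{t<0\}}$ is $-\mathrm{p.v.}\,(i\tau)^{-1}$ plus $\pi$ times the Dirac mass. So Parseval's formula gives

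$$\int_{\mathbb R}\oint W\cdot\phi\,dt=\frac12\sum_\pm w_\pm\cdot I_\pm+\mathcal Q,\qquad\mathcal Q=\frac1{2\pi}\sum_{n\ge0}\int_{\mathbb R}Q_n\,d\tau,\tag{3.9}$$

where $Q_n$ is the contribution of the modes $1\pm n$.

For $n=0$, real and imaginary parts decouple, and

$$Q_0=\operatorname{Re}\frac1{A_1}\left(\frac{|\widehat{\operatorname{Re}W_1}|^2}{1-q}+\frac{|\widehat{\operatorname{Im}W_1}|^2}{1+q}\right)\ge0.$$

For $n\ge1$, let $X$, $Y$, $V$ be the transforms of $\sigma_{1+n}$, $\overline{\sigma_{1-n}}$, $\overline{W_{1-n}}$. By (3.4) and (3.5),

$$Y=\frac V{A_{n-1}}-q\,\frac{n+1+s}{n-1-s}X,\qquad\widehat{W_{1+n}}=(1-q^2)A_{n+1}X+q\,\frac{n-2-s}{n+2+s}V.\tag{3.10}$$

We have $\phi_{1+n}=\sigma_{1+n}$. The transform of $\overline{\phi_{1-n}}$ is $\frac s{1+s}Y$ for $n=1$, is $Y+\frac{3q}{1-s}X$ for $n=2$, and is $Y$ for $n\ge3$. Substituting (3.10),

$$Q_n=\operatorname{Re}(b_n)|V|^2+(1-q^2)\operatorname{Re}(A_{n+1})|X|^2+q\operatorname{Re}(c_nV\bar X).$$

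Here $b_1=\zeta_1$, $b_n=1/A_{n-1}$ for $n\ge2$, and

$$c_1=\frac{5-s}{(1-s)(3+s)},\qquad c_2=\frac{3s}{(1+s)(4+s)},\qquad c_n=\frac{-6n}{(n-1+s)(n+2+s)}\quad(n\ge3).$$

**Step 4: positivity.** Since $q^2\le\frac19$,

$$\kappa_n:=\frac{q^2|c_n|^2}{4(1-q^2)\operatorname{Re}b_n\operatorname{Re}A_{n+1}}\le\frac{|c_n|^2}{32\operatorname{Re}b_n\operatorname{Re}A_{n+1}}.$$

Use (3.7), (3.8), the bound on $\arg A_k$, and $\langle1\rangle\langle3\rangle\ge\frac34\langle2\rangle^2$. They give

$$\kappa_1\le\frac{25+\tau^2}{32\langle2\rangle(3+\tau^2)}\le\frac{25}{192},\qquad\kappa_2\le\frac{9\langle2\rangle^2}{32\langle1\rangle\langle3\rangle(8+\tau^2)}\le\frac3{64},$$

$$\kappa_n\le\frac1{32}\cdot\frac43\cdot\frac{36n^2}{(n^2-1)(n^2-4)}\le\frac{27}{80}\qquad(n\ge3).$$

So each $Q_n$ is at least a fixed positive multiple of the sum of its two diagonal terms. It is also at least $1-\kappa_n$ times either one of them.

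By (3.8), $(1-q^2)\operatorname{Re}A_3\ge1/(3\langle1\rangle)$. Also $|\widehat{\bar\rho}|\le|\widehat{\sigma_3}|/\langle1\rangle$. Keeping only $Q_1$ and $Q_2$, and using $167\cdot61>100^2$, we find

$$\mathcal Q\ge\frac{167}{192}\|W_0\|_{L^2}^2+\frac{61}{192}\|\rho\|_{L^2}^2\ge\frac{25}{24}\|W_0\|_{L^2}\|\rho\|_{L^2}.$$

Combining this with (3.3), (3.6) and (3.9) gives

$$\tfrac16(|I_+|^2+|I_-|^2)+\tfrac1{25}\mathcal Q\le C(1+|I_+|+|I_-|).$$

Thus $|w_\pm|+\mathcal Q\le C$. By (3.7), (3.8) and (3.10), it follows that

$$\sum_{k\ne\pm1}\|W_k\|_{L^2}^2+\sum_\pm\|W_{\pm1}(\cdot+h)-W_{\pm1}\|_{L^2}^2\le C\qquad(|h|\le1).\tag{3.11}$$

**Step 5: blow-up.** Evaluate (3.1) and (3.2) at $t=-N$. Since $N$ is arbitrary, we get $|u(x)|\le C|x|$. Letting $N\to\infty$ in (3.1) and (3.11), we see that (3.11) also holds for $U$ on $(-\infty,-1)$.

By (L3), every sequence $r\to0$ has a subsequence along which $u(rx)/r\to u_*$ locally uniformly and $\sigma(rx)\rightharpoonup\sigma_*$. The tails of the convergent integrals (3.11) tend to zero. Hence $u_*/|x|$ has only the modes $\pm1$, and these do not depend on $t$. That is, $u_*$ is linear.

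Since $Lu_*\doteq-\sigma_*$, the field $\sigma_*$ is constant. Then $|u_*|=\sigma_*\cdot u_*$ is both linear and nonnegative, so $u_*=0$. ∎

## 4. The one-phase problem

For a unit vector $e$, put $\mathcal Lw=e\cdot L(we)$. With $\theta$ the angle between $y$ and $e$,

$$\mathcal Lw(x)=\mathrm{p.v.}\int\big(w(x)-w(x+y)\big)\frac{1+3q\cos2\theta}{2\pi(1-q^2)|y|^3}\,dy.$$

The factor $3$ is $G_0(-3)/G_2(-3)$. The kernel is nonnegative because $|q|\le\frac13$.

For $\varphi\in C_c(\mathbb R^2)$, write $v=\mathcal S\varphi$ if $v$ is continuous, vanishes at infinity, and satisfies $v\ge\varphi$, $\mathcal Lv\ge0$, and $\mathcal Lv=0$ in $\{v>\varphi\}$. The maximum principle gives

$$\|\mathcal S\varphi-\mathcal S\varphi'\|_\infty\le\|\varphi-\varphi'\|_\infty.\tag{4.1}$$

Let $\mathcal P$ be the set of profiles $P(x)=c(x\cdot\omega)_+^{3/2}$ with $c\ge0$ and $|\omega|=1$. On functions of $x\cdot\omega$, the operator $\mathcal L$ is a multiple of the one-dimensional half-Laplacian. Therefore

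$$\mathcal LP\doteq\tfrac32\hat{\mathcal L}(\omega)\,c\,(x\cdot\omega)_-^{1/2}.\tag{4.2}$$

We use the following special case of [RW, Theorem 1.3]. That theorem extends [CRS, FRS] to kernels that may vanish in some directions, as ours does for the Stokes system.

**Theorem A.** Let $\varphi$ have compact support and $\|\varphi\|_{C^{9/4}}\le N$. Then $v=\mathcal S\varphi$ satisfies $\|v\|_{C^{3/2}(\mathbb R^2)}\le CN$. For each $y\in\partial\{v>\varphi\}$ there is $P\in\mathcal P$ such that
$$|(v-\varphi)(x)-P(x-y)|\le CN|x-y|^{7/4}\qquad(|x-y|\le1).$$
The constant is independent of $e$.

Since $v-\varphi$ is bounded, the coefficient of $P$ is at most $CN$, and the last estimate extends to all $x$.

We localize as follows. Suppose $w\ge0$ is continuous, $0\le\mu\in L^p$, and $w\mu=0$ in $B_2$. Then

$$v:=\mathcal L^{-1}(\eta\mu)\quad\text{satisfies}\quad v=\mathcal S(\chi v-\eta w).\tag{4.3}$$

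Indeed, $v\ge0$, and $v$ exceeds this obstacle by $(1-\chi)v+\eta w\ge0$, which vanishes almost everywhere on $\{\eta\mu\ne0\}$.

**Lemma 4.** Suppose $w,\mu\ge0$, $w\mu=0$ and $\mathcal Lw\doteq\mu$ in $\mathbb R^2$. Suppose also that, for some $\beta<\frac12$,
$$R^{-1}\sup_{B_R}w+\|\nabla w\|_R+\|\mu\|_R\le C_0R^\beta\qquad(R\ge1).$$
Then $w$ is affine.

*Proof.* The hypotheses are invariant under $w\mapsto R^{-1-\beta}w(R\,\cdot)$ for $R\ge1$. So a Hölder bound on $B_1$, valid for all such $w$, gives one on $B_4$. By Morrey's inequality we start with a $C^{1/5}$ bound.

Suppose we have a $C^b$ bound, with $b<2$ noninteger. By (L2), the obstacle in (4.3) is $\varphi=-\chi\mathcal L^{-1}J$. By (L1), it is bounded in $C^{1+b}$.

If $1+b<\frac94$, mollify $\varphi$ at scale $h$ and apply (4.1) and Theorem A. Second differences of $v$ with step $d$ are then at most $Ch^{1+b}(1+d^{3/2}h^{-9/4})$. Taking $h=d^{2/3}$ bounds $v$, and hence $w|_{B_1}$, in $C^{2(1+b)/3}$.

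This gives successively $b=\frac15,\frac45,\frac65,\frac{22}{15}$. At the last value $\varphi\in C^{9/4}$, so Theorem A bounds $w$ in $C^{3/2}(B_1)$. Rescaling yields $[\nabla w]_{C^{1/2}(B_R)}\le CR^{\beta-1/2}\to0$. ∎

The next lemma extends Theorem A to approximate free boundary points.

**Lemma 5.** In Theorem A, put $w=v-\varphi$ and $\mu=\mathcal Lv$. If $\varrho$ is small and $w(0)+\mu(0)\le N\varrho^2$, then some $P\in\mathcal P$ satisfies
$$|w-P|\le CN\varrho^{3/2+1/100}\quad\text{in }B_\varrho.$$

*Proof.* Take $N=1$ and $R=\varrho^{49/50}$. Note that $\mu$ has compact support and $\|\mu\|_{C^{1/2}}\le C$.

Suppose first that $B_R$ does not meet $\partial\{w>0\}$. We take $P=0$. If $w=0$ in $B_R$, there is nothing to prove. Otherwise $\mu=0$ in $B_R$, and $\mu(y)\le C|y|^{1/2}$ everywhere. Then $v=\mathcal L^{-1}\mu$ satisfies $|D^2v|\le CR^{-1/2}$ in $B_{R/2}$. So for $x\in B_\varrho$,
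$$w(x)\le w(x)+w(-x)\le2w(0)+C\varrho^2R^{-1/2}\le C\varrho^{3/2+1/100}.$$

Now suppose $y\in B_R\cap\partial\{w>0\}$. Let $P=c(x\cdot\omega)_+^{3/2}$ be the profile at $y$. Put $t=y\cdot\omega$ and $Z=w-P(\cdot-y)$. We claim that

$$c|t|^{3/2}\le CR^{19/12}.\tag{4.4}$$

If $t\le0$, then $c|t|^{3/2}=w(0)-Z(0)\le CR^{7/4}$, which suffices.

If $t>0$, use $[\nabla Z]_{1/2}\le C$ and $|Z|\le C|x-y|^{7/4}$. Split the integrals defining $\mathcal LZ$ at the radii $h=R^{7/6}$ and $4R$. In the outermost region, estimate the difference of the two kernels. This gives
$$|\mathcal LZ(0)-\mathcal LZ(y)|\le C\big(h^{1/2}+R^{7/4}/h+R^{3/4}\big)\le CR^{7/12}.$$
On the other hand, $\mathcal Lw(0)-\mathcal Lw(y)=O(R)$, because $\mu(y)=0$, $\mu(0)\le\varrho^2$ and $\mathcal L\varphi$ is Lipschitz. By (4.2), $ct^{1/2}\le CR^{7/12}$. This proves (4.4).

Since $c\le C$, (4.4) gives $|P-P(\cdot-y)|\le Cc|t|R^{1/2}\le CR^{14/9}$ in $B_R$. Hence $|w-P|\le CR^{14/9}\le C\varrho^{3/2+1/100}$ there. ∎

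## 5. Hölder continuity of the traction

**Lemma 6.** Let $u$ solve (2.1) in $B_4$, with $g(0)=1$ and $K\le\varepsilon\le C_0$. Suppose $u=\ell+v$, where $\ell$ is affine and (2.2) holds. Suppose also that, for some constant vector $m$,

$$\|(\nabla\ell)^T(\sigma-m)\|_{L^1(B_2)}\le C_0\varepsilon^2.\tag{5.1}$$

Then $(F-F_{B_1})/\varepsilon$ is bounded in $H^{1/4}(B_1)$. In particular, it lies in a fixed compact subset of $L^p(B_1)$.

*Proof.* Let $\Delta_h$ denote the difference with a small step $h$, and put $Z=\Delta_h(\chi v)$. Then $\|Z\|_{L^2}\le C\varepsilon|h|$. By (L1) and (L2),

$$c\|\eta Z\|_{H^{1/2}}^2\le-\int\eta^2Z\cdot\Delta_hF+C\varepsilon^2|h|^2.$$

On the support of $\eta$ we have $Z=\Delta_hu-(\nabla\ell)h$ and $\Delta_hF=g\Delta_h\sigma+O(\varepsilon|h|^\gamma)$. The friction law gives $\Delta_hu\cdot\Delta_h\sigma\ge0$. Summing by parts and using (5.1),

$$c\|\eta Z\|_{H^{1/2}}^2\le\int\Delta_{-h}(\eta^2g)\,h\cdot(\nabla\ell)^T(\sigma-m)+C\varepsilon^2|h|^{1+\gamma}\le C\varepsilon^2|h|^{1+\gamma}.$$

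Since $(1+\gamma)/2>\frac34$, it follows that $\|\eta v\|_{H^{5/4}}\le C\varepsilon$. Now (L2) gives the bound on $F$. The embedding $H^{1/4}(B_1)\subset L^p(B_1)$ is compact because $p<\frac83$. ∎

**Corollary 7.** For every $x_0\in\mathcal O$, $D_\beta(x_0,r)\to0$ as $r\to0$.

*Proof.* Since $F$ is bounded, it suffices to show $E(x_0,r)\to0$. If $u(x_0)\ne0$, then $\sigma=u/|u|$ is continuous at $x_0$.

If $u(x_0)=0$, the rescalings of $u$ tend to $0$ by Proposition 3. Lemma 6 applies to them with $\ell=0$ and fixed $\varepsilon$. So the rescalings of $F$ are precompact in $L^p(B_1)$. Every limit is constant, because $Lu\doteq-F$. ∎

This is the separation statement: different slip directions cannot meet. We now make it quantitative.

**Lemma 8.** For $0<\beta\le\frac12$ there is $\varepsilon_0>0$, depending also on the upper and lower bounds of $g$, with the following property. Suppose
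$$B:=B_{r/\varepsilon_0}(x)\subset\mathcal O,\qquad D_\beta(x,r)\le\varepsilon\le\varepsilon_0,\qquad Kr^\gamma\le\varepsilon_0\varepsilon,$$
and that one of the following holds:

- (a) $\beta<\frac12$;
- (b) $u$ has no zero in $B$;
- (c) $|u|\le\varepsilon_0\varepsilon r$ in $B$.

Then $D_\beta(x,r/2)\le2^{-\beta}\varepsilon$.

*Proof.* For $r/2\le r'\le r$ we have $E(x,r')\le2E(x,r)$. So it suffices to prove $E(x,r)\le\varepsilon/4$.

Normalize $x=0$, $r=1$ and $g(0)=1$, and take a sequence of counterexamples with $\varepsilon_0\to0$. We pass to subsequences freely. Let $\ell_j$ be given by (L3), and put

$$m_j=(\sigma_j)_{B_1},\qquad s_j=\frac{\sigma_j-m_j}{\varepsilon_j},\qquad v_j=\frac{u_j-\ell_j}{\varepsilon_j},\qquad\lambda_j=\sup_{B_1}|\ell_j|.$$

Then $m_j\to m$, $v_j\to v$ locally uniformly, and $s_j\rightharpoonup s$ in $L^p_{\rm loc}$. Moreover $Lv\doteq-s$ and $\|s\|_R\le CR^\beta$ for $R\ge1$. We reach a contradiction once we show that $s$ is constant and that $s_j\to s$ strongly in $L^p(B_1)$.

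There are two cases.

- **Case I:** $\lambda_j=O(\varepsilon_j)$. We may then take $\ell_j=0$. Put $u_*=v$. Lemma 6 gives strong convergence.
- **Case II:** $\lambda_j/\varepsilon_j\to\infty$. Then $u_j/\lambda_j$ converges locally uniformly to a nonzero affine map $u_*$.

In both cases $|u_*|=m\cdot u_*$. If $u_*\equiv0$, we are in Case I, $s$ is constant, and we are done. This covers (c).

Otherwise $|m|=1$ and $u_*=|u_*|m$. On a small ball where $u_*\neq0$ we have $|\sigma_j|=1$ for large $j$, so $1-|m_j|=O(\varepsilon_j)$. We may therefore replace $m_j$ by $m_j/|m_j|$, which changes $s$ by a constant. Then

$$m_j\cdot s_j\le0,\qquad\text{and}\qquad m_j\cdot s_j=-\tfrac12\varepsilon_j|s_j|^2\ \text{ wherever }u_j\ne0.\tag{5.2}$$

*Case I.* Put $w=m\cdot v$ and $\mu=-m\cdot s$. Then $v=wm$ and $\mathcal Lw\doteq\mu$. We have $w\ge0$, and (5.2) gives $\mu\ge0$ and $w\mu=0$. Under (a), $w$ is affine by Lemma 4. Under (b), (5.2) gives $\mu=0$, so again $w$ is affine. Hence $s$ is constant.

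*Case II.* The nonnegative affine function $m\cdot u_*$ is constant, so $u_*\equiv m$. By (5.2), $m\cdot s=0$. Let $\perp$ denote the component perpendicular to $m_j$, or to $m$ in the limit. From $u_j=|u_j|\sigma_j$ we get

$$v_j^\perp+\ell_j^\perp/\varepsilon_j=|u_j|\,s_j^\perp.\tag{5.3}$$

In particular $\sup_{B_1}|\ell_j^\perp|\le C\varepsilon_j(1+\lambda_j)$.

Suppose $\lambda_j\to\infty$. Dividing (5.3) by $|u_j|$ shows that $s_j^\perp$ converges locally uniformly to an affine function. This function is constant by the growth bound. Also $|m_j\cdot s_j|\le\varepsilon_j|s_j^\perp|^2\to0$ locally uniformly, and we are done.

Suppose instead $\lambda_j\to\lambda<\infty$. By (5.2), $m_j\cdot(\sigma_j-m_j)=O(\varepsilon_j^2)$ in $L^1(B_2)$. Both $\nabla\ell_j^\perp$ and $\sigma_j^\perp$ are $O(\varepsilon_j)$ there. So (5.1) holds, and the convergence is strong. By (5.3), $v^\perp-\lambda s^\perp$ is affine. Together with $Lv\doteq-s$ and $m\cdot s=0$, this gives
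$$\big(\lambda+m^\perp\cdot\hat T(\xi)m^\perp\big)\,\widehat{s^\perp}=0\qquad(\xi\ne0),$$
where $m^\perp$ is a unit vector perpendicular to $m$. The factor in parentheses is positive. So $s$ is a polynomial, and it is constant by the growth bound. ∎

**Corollary 9.** For every $\beta<\frac12$, we have $F,\sigma,\nabla u\in C^\beta_{\rm loc}(\mathcal O)$.

*Proof.* Fix $x_0\in\mathcal O$. For $|x-x_0|\le r_0$ we have $D_\beta(x,r_0)\le4D_\beta(x_0,r_0)$. By Corollary 7, we can choose $r_0$ so small that, for all these $x$,
$$D_\beta(x,r_0)\le\varepsilon_0,\qquad Kr_0^\gamma\le\varepsilon_0^2,\qquad B_{r_0/\varepsilon_0}(x)\subset\mathcal O.$$
Iterate Lemma 8(a) with $r=2^{-k}r_0$ and $\varepsilon=\varepsilon_0(r/r_0)^\beta$. This gives $E(x,r)\le Cr^\beta$, so $F\in C^\beta$ near $x_0$ by Campanato's criterion. The claims for $\sigma=(F+f)/g$ and $u=-TF$ follow. ∎

## 6. Proof of Theorem 1

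### The expansion

Let $0\in\mathcal F$ and $g(0)=1$. Put $e=\sigma(0)$, which is a unit vector by continuity. Let $\mathcal L$ be the corresponding operator of §4, and let $\perp$ denote the projection orthogonal to $e$. All constants below are locally uniform in the free boundary point. For small $r$, set

$$a=\min\{\tfrac14,\gamma-\tfrac12\},\qquad\beta=\tfrac12-\tfrac a{2000},\qquad N=r^{\beta-1/2}.$$

Near $0$ we have $|u|\le2\,u\cdot e$, and the $C^{1,\beta}$ function $u\cdot e$ has a minimum at $0$. Hence $|u|\le C|x|^{1+\beta}$. Define

$$u_r=r^{-3/2}u(r\,\cdot),\qquad w_r=e\cdot u_r,\qquad\mu_r=r^{-1/2}\big(1-|\sigma(r\,\cdot)|\big).$$

In $B_4$ we have $w_r,\mu_r\ge0$ and $w_r\mu_r=0$. Both functions vanish at $0$. By Corollary 9 and the identity $u^\perp=|u|\sigma^\perp$,

$$\|u_r\|_{C^{1,\beta}(B_4)}+\|\mu_r\|_{C^\beta(B_4)}\le CN,\qquad\|u_r^\perp\|_{C^\beta(B_4)}\le CNr^\beta\le Cr^a.\tag{6.1}$$

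Since $1-e\cdot\sigma=1-|\sigma|+O(|x|^{2\beta})$ and $f,g\in C^\gamma$,

$$e\cdot Lu_r\doteq\mu_r+O(r^a)\qquad\text{in }B_2.\tag{6.2}$$

By (L1) and (L2),

$$\mathcal L(\eta w_r)=\eta\mu_r+e\cdot J+\eta\,O(r^a)-e\cdot L(\eta u_r^\perp),\qquad\|J\|_{C^{1,\beta}\cap L^1}\le CN.$$

Apply $\mathcal L^{-1}$. The operator $\mathcal L^{-1}e\cdot L$ is a singular integral of order zero. So by (6.1), the last two terms contribute $O(r^a)$ in $L^\infty$. Let $v=\mathcal L^{-1}(\eta\mu_r)$. Its obstacle in (4.3) is then

$$\chi v-\eta w_r=\varphi^*+O(r^a),\qquad\varphi^*=-\chi\mathcal L^{-1}(e\cdot J),\qquad\|\varphi^*\|_{C^{9/4}}\le CN.$$

Put $v^*=\mathcal S\varphi^*$, $w^*=v^*-\varphi^*$ and $\mu^*=\mathcal Lv^*$. By (4.1),
$$\|v^*-v\|_\infty+\|w^*-w_r\|_{L^\infty(B_1)}\le Cr^a.$$
Both $v$ and $v^*$ are bounded by $CN$ in $C^{5/4}(B_1)$. Splitting the integral defining $\mathcal L$ at radius $h=r^{4a/5}$ gives
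$$\mu^*(0)=\mathcal L(v^*-v)(0)\le C(Nh^{1/4}+r^a/h)\le CNr^{a/5}.$$

Thus Lemma 5 applies to $w^*$ with $\varrho=r^{a/10}$. Since $N=\varrho^{-1/200}$, it gives $P\in\mathcal P$ with $|w_r-P|\le C\varrho^{3/2+1/200}$ in $B_\varrho$.

Scale back and put $R=r\varrho$. For some $\delta=\delta(\gamma)\in(0,\frac14)$ and every small $R$, we have found $P_R\in\mathcal P$ with
$$|e\cdot u-P_R|\le CR^{3/2+\delta}\quad\text{in }B_R.$$
By homogeneity, $\sup_{B_1}|P_R-P_{R/2}|\le CR^\delta$. So along dyadic radii $P_R$ converges, at rate $R^\delta$, to some $P\in\mathcal P$. Finally, $|u^\perp|\le C|x|^{1+2\beta}$. Therefore

$$|u-Pe|\le C|x|^{3/2+\delta}.\tag{6.3}$$

This proves part 2.

### Optimal regularity

Fix $x_0\in\mathcal O$, and repeat the proof of Corollary 9 with $\beta=\frac12$. If $u(x_0)\ne0$, alternative (b) of Lemma 8 applies at every step, once $r_0$ is small.

If $u(x_0)=0$, then (6.3) gives $|u|\le C_1\operatorname{dist}(\cdot,\{u=0\})^{3/2}$ near $x_0$. At each step, either (b) holds or $u$ has a zero in $B_{r/\varepsilon_0}(x)$. In the second case, on that ball,
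$$|u|\le C_1(2r/\varepsilon_0)^{3/2}\le\varepsilon_0^2r_0^{-1/2}r^{3/2}=\varepsilon_0\varepsilon r,$$
provided $r_0$ was chosen small enough. So (c) holds.

The iteration therefore continues at all scales. It gives $F,\sigma,\nabla u\in C^{1/2}$ near $x_0$, which proves part 1.

### The free boundary

Let $x,y\in\mathcal F$ and $d=|x-y|$. Comparing the expansions of $|u|$ at $x$ and $y$ on a ball of radius $d^{1/2}$ gives
$$|c_x\omega_x-c_y\omega_y|\le Cd^{\delta/2}.$$
Hence $\{c_x>0\}$ is open in $\mathcal F$, and $\omega_x$ is locally $C^{\delta/2}$ on it.

Suppose $c_{x_0}>0$ and that $x,y\in\mathcal F$ are near $x_0$. Since $u(y)=0$, the expansion at $x$ gives $(y-x)\cdot\omega_x\le Cd^{1+2\delta/3}$. Exchanging $x$ and $y$, we obtain
$$|(y-x)\cdot\omega_x|\le Cd^{1+\delta/2}.$$
By Whitney's extension theorem, $\mathcal F$ is contained near $x_0$ in a $C^{1,\delta/2}$ graph with normal $\omega_{x_0}$ at $x_0$.

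Each side of the graph is connected and misses $\mathcal F$. So on each side $u$ vanishes either everywhere or nowhere. By (6.3), it vanishes nowhere on the side toward $\omega_{x_0}$.

Suppose the same were true on the other side. Then $|\sigma|=1$ near $x_0$, so $\mu_r=0$ in $B_2$ for small $r$. Letting $r\to0$ in (6.2) would make $\mathcal LP$ constant in $B_2$, contradicting (4.2).

So $u=0$ on the other side, and $\mathcal F$ coincides with the graph. This proves part 3. By Lemma 2, Theorem 1 follows. ∎

## References

[ADN] S. Agmon, A. Douglis, L. Nirenberg, Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions II, *Comm. Pure Appl. Math.* 17 (1964).

[ALP] M. Allen, E. Lindgren, A. Petrosyan, The two-phase fractional obstacle problem, *SIAM J. Math. Anal.* 47 (2015).

[An] J. Andersson, Optimal regularity for the Signorini problem and its free boundary, arXiv:1310.2511.

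[AS] M. Allen, W. Shi, The two-phase parabolic Signorini problem, arXiv, 2013.

[CRS] L. Caffarelli, X. Ros-Oton, J. Serra, Obstacle problems for integro-differential operators: regularity of solutions and free boundaries, arXiv:1601.05843.

[DL] G. Duvaut, J.-L. Lions, *Inequalities in Mechanics and Physics*, Springer, 1976.

[FRS] A. Figalli, X. Ros-Oton, J. Serra, Regularity theory for nonlocal obstacle problems with critical and subcritical scaling, arXiv:2306.16008.

[Fu] H. Fujita, A mathematical analysis of motions of viscous incompressible fluid under leak or slip boundary conditions, *RIMS Kôkyûroku* 888 (1994).

[KS] D. Knees, A. Schröder, Global spatial regularity for elasticity models with cracks, contact and other nonsmooth constraints, WIAS Preprint 1673 (2012).

[MM] S. Mayboroda, V. Maz'ya, Boundedness of the gradient of a solution and Wiener test of order one for the biharmonic equation, *Invent. Math.* 175 (2009).

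[Ne] J. Nečas, On regularity of solutions to nonlinear variational inequalities for second-order elliptic systems, *Rend. Mat.* (1975), 481–498.

[RS] A. Rüland, W. Shi, Higher regularity for the Signorini problem for the homogeneous, isotropic Lamé system, arXiv:2101.00439.

[RW] X. Ros-Oton, M. Weidner, Obstacle problems for nonlocal operators with singular kernels, arXiv:2308.01695.

[Sa] N. Saito, On the Stokes equation with the leak and slip boundary conditions of friction type: regularity of solutions, *Publ. RIMS* 40 (2004), 345–383.

[Sc] R. Schumann, Regularity for Signorini's problem in linear elasticity, *Manuscripta Math.* 63 (1989).
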